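\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OQ}{\overline{\mathbb{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title[Hyper- and superelliptic equations]{Sharper height bounds for hyper- and superelliptic equations over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
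Let $f$ be a polynomial of degree $n$ with simple zeros and $S$-integral coefficients in a number field. We give effective bounds for the $S$-integral solutions of $f(x)=by^m$. If $\gcd(m,n)\geq 3$, we prove that $h(x)\leq C(1+h(f))$, where $C$ depends on $f$ only through its degree and leading coefficient. This order of growth in $h(f)$ is best possible. For all $m\geq3$, and for $m=2$ with $n$ odd, we bound $h(x)$ in terms of a power of the discriminant of $f$ whose exponent is independent of $n$. The proofs do not use linear forms in logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Z[X]$ have degree $n\geq 2$ and discriminant $D(f)\neq0$, and let $H$ be the largest absolute value of its coefficients. By theorems of Siegel, the equation
\begin{equation}\label{1.1}
y^m=f(x)\qquad(m\geq2,\ mn\geq 6)
\end{equation}
has finitely many integer solutions. Baker \cite{Ba} was the first to bound them. Brindza, Evertse and Gy\H{o}ry \cite{BrEG} and Bugeaud \cite{Bu} separated the role of $H$ from that of $D(f)$. In \cite{Bu}, the bound for $\log|x|$ contains $|D(f)|$ to a power of order $mn$. B\'erczes, Evertse and Gy\H{o}ry \cite{BEG} gave completely explicit bounds over the $S$-integers of a number field. These were extended to multiple zeros, with a better dependence on the constant $b$ below, in \cite{BB}. For Mordell's equation $y^2=x^3+k$, Pasten \cite{Pa1} has recently proved $\log|x|\ll_\ve|k|^{1/2+\ve}$.

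All these results rest on linear forms in logarithms, and they bound $\log|x|$ by a power of $H$. One expects that $|x|$ itself is bounded by a power of $H$. This is known under Runge's condition (see Walsh \cite{Wa}), and for $f=a_0X^m+a_m$ with $a_0$ fixed by Feldman's theorem \cite{Fe}.

We prove the expected bound whenever the curve \eqref{1.1} has at least three points at infinity and the leading coefficient $a_0$ of $f$ is fixed:
\[
|x|\leq(2H)^{C(n,a_0)}\qquad\text{if }\gcd(m,n)\geq3 .
\]
Without the condition on $\gcd(m,n)$, we remove the degree from the exponent of the discriminant in all cases except $m=2$, $n$ even. For monic $f$ our results give
\[
\log|x|\ll_{m,n,\ve}|D(f)|^{2m+6+\ve}\log 2H\quad(m\geq3),
\]
\[
\log|x|\ll_{n,\ve}|D(f)|^{4+\ve}\log 2H\quad(m=2,\ n\text{ odd}).
\]
All constants are effective, and all results hold over $S$-integers.

The classical proofs pass to a cover on which there are functions with zeros and poles only at infinity, and for this they adjoin two or three zeros of $f$. We work instead with arbitrary divisors at infinity, carrying very small rational weights. These divisors need not be torsion. For $m\geq3$ it is then enough to adjoin one zero of $f$, and none if $\gcd(m,n)\geq 3$.

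Several ideas are borrowed. Playing a large solution against an auxiliary approximation found by the box principle is Bombieri's effective form of the Thue--Siegel principle \cite{Bo2}. Non-vanishing by means of semistability goes back to Faltings and W\"ustholz \cite{FW}, and interpolation determinants to Laurent. In Section \ref{S4} we make many numbers congruent at once, so that only a small power of the modulus is lost. This device comes from the recent subexponential bounds for the $abc$ problem over $\Q$, due to Zhang and to Pasten; see \cite{Pa2}. It is the reason why $Q_S$ occurs below with an arbitrarily small exponent.

\section{Results}

For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual or a $p$-adic absolute value of $\Q$, and let $d_v$ be the local degree. For real numbers $\phi_v$, almost all zero, we write
\[
\int\phi_v:=\frac1{[F:\Q]}\sum_v d_v\phi_v .
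\]
Thus $h(x)=\int\log\max(1,|x|_v)$, and $\int\log|x|_v=0$ for $x\neq0$. The norm of a finite place $v$ is $Nv$.

Let $K$ be a number field of degree $d$ and discriminant $D_K$. Let $S$ be a set of $s$ places of $K$ containing the infinite ones, $O_S$ the ring of $S$-integers, and $Q_S$ the product of the norms of the finite places in $S$. Let
\[
f=a_0X^n+\dots+a_n\in O_S[X],\qquad n\geq2,\quad a_0D(f)\neq0,
\]
let $b\in O_S\setminus\{0\}$, and put $g:=f/a_0$. We consider
\begin{equation}\label{eq}
f(x)=by^m\qquad\text{in }x,y\in O_S .
\end{equation}
Put $h(f):=\int\log\max(1,|a_0|_v,\dots,|a_n|_v)$, and define $\hh$ in the same way with $|b|_v$ included in the maximum. Since $h(y)\leq nh(x)+2\hh+\log(n+1)$, we state bounds for $h(x)$ only.

Call a prime ideal $\fp$ of $K$ \emph{exceptional} if $b/a_0$ is not a unit at $\fp$ or $g$ is not integral at $\fp$. Put $\nu_\fp:=n$ for exceptional $\fp$, and $\nu_\fp:=\min(n,2\ord_\fp D(g))$ otherwise. Define
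\[
\Delta:=|D_K|^n\prod_\fp(N\fp)^{\nu_\fp},\qquad R:=\prod_{\ord_\fp(b/a_0)\neq0}N\fp .
\]
If $K=\Q$, $b=1$ and $f\in\Z[X]$ is monic, then $\Delta\leq D(f)^2$. In general (see Section \ref{S31}),
\begin{equation}\label{Delta}
\Delta\leq n^{4nd}|D_K|^ne^{6nd\hh}.
\end{equation}

Throughout, $0<\ve\leq1$ is arbitrary, and $c$ denotes an effectively computable positive absolute constant, not always the same. Every $m\geq3$ has a divisor $\ell$ as in our first theorem.

\begin{theorem}\label{T1}
Let $\ell$ be a divisor of $m$ which is an odd prime or $4$. Then every solution of \eqref{eq} satisfies
\[
h(x)\leq e^{c\ell^2n^2s/\ve^2}\big(\Delta^{1+\ve}Q_S^{n\ve}\big)^{\ell+3}(1+h(f)).
\]
\end{theorem}

If $\gcd(m,n)\geq3$, we can choose $\ell$ dividing $n$. Then the discriminant of $f$ disappears.

\begin{theorem}\label{T2}
Let $\ell$ be a common divisor of $m$ and $n$ which is an odd prime or $4$. Then every solution of \eqref{eq} satisfies
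\[
h(x)\leq e^{c\ell^2ns/\ve^2}\big((|D_K|R)^{1+\ve}Q_S^{\ve}\big)^{\ell+3}(1+h(f)).
\]
\end{theorem}

The solution $(x,y)=(u,1)$ of $(x-u)^n+1=y^m$ shows that the factor $1+h(f)$ cannot be replaced by one of smaller order. Our last result concerns the hyperelliptic case.

\begin{theorem}\label{T3}
Let $m=2$, $n\geq3$, and let $(x,y)$ be a solution of \eqref{eq}.

{\rm(i)} We have
$h(x)\leq e^{cn^3s/\ve^2}\big(\Delta^{1+\ve}Q_S^{n\ve}\big)^{4n}(1+h(f))$.

{\rm(ii)} If $n$ is odd, then also
$h(x)\leq e^{cn^2s/\ve}\Delta^{2+\ve}Q_S^{cn}(1+h(f))$.
\end{theorem}

For comparison, Theorems 2.1 and 2.2 of \cite{BEG} give the bounds
\[
(6ns)^{14m^3n^3s}|D_K|^{2m^2n^2}Q_S^{3m^2n^2}e^{8m^2n^3d\hh},\qquad
(4ns)^{212n^4s}|D_K|^{8n^3}Q_S^{20n^3}e^{50n^4d\hh}.
\]
By \eqref{Delta}, Theorem \ref{T1} with $\ve=1$ replaces the first by $e^{c\ell^2n^2s}(|D_K|Q_Se^{d\hh})^{c\ell n}$. Theorem \ref{T3}(i) replaces the second by $e^{cn^3s}(|D_K|Q_Se^{d\hh})^{cn^2}$. We do not compute $c$. Moreover, $e^{As}\ll_{A,d,\ve}Q_S^\ve$ for every $A>0$, so Theorem \ref{T1} yields
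\[
h(x)\ll_{\ell,n,d,\ve}\Delta^{\ell+3+\ve}Q_S^\ve(1+h(f)).
\]

We have not obtained a bound linear in $h(f)$ alone when $\gcd(m,n)\leq2$. For $y^2=x^3+k$ such a bound would be a weak form of Hall's conjecture, and for this equation \cite{Pa1} remains stronger than Theorem \ref{T3}. The exponent of $\Delta$ still grows with $\ell$, and it grows with $n$ when $m=2$ and $n$ is even. We do not improve the bound for $m$ in \cite[Theorem 2.3]{BEG}.

\section{Notation and auxiliary results}

Write $g=(X-\alpha_1)\cdots(X-\alpha_n)$, and let $\ell\geq2$ be a divisor of $m$. Put $\delta_v:=1$ for infinite $v$ and $\delta_v:=0$ for finite $v$. Constants $c_0,c_1,\dots$ are absolute and effective, and keep their values. We have
\begin{equation}\label{roots}
\max(1,|\alpha_1|_v,\dots,|\alpha_n|_v)\leq2^{\delta_v}\max_i|a_i/a_0|_v .
\end{equation}
In particular $h(x)\leq h(f)+\log2$ if $y=0$. From now on $(x,y)$ is a solution of \eqref{eq} with $y\neq0$.

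\subsection{Discriminant estimates}\label{S31}

Let $m_v:=\max(|b|_v,|a_0|_v,\dots,|a_n|_v)$. At an exceptional prime $v$, one of $(m_v/|a_0|_v)^{d_v}$ and $(m_v/|b|_v)^{d_v}$ is at least $Nv$. By the product formula, the norms of the exceptional primes therefore have product at most $e^{2d\hh}$. The product of $(N\fp)^{\ord_\fp D(g)}$ over the other primes is at most $(n^{2n-1}e^{(2n-2)h(f)})^d$, by the proof of \cite[Lemma 4.1]{BEG}. This gives \eqref{Delta}.

\begin{lemma}\label{Ldisc}
Let $M$, of degree $d_M$ over $\Q$, be obtained from $K$ by at most four successive extensions of degree at most $n+\ell$. Let $\rho_\fp$ be the number of $K$-embeddings $M\to\overline{K_\fp}$ whose image generates a ramified extension of $K_\fp$. Then
\[
|D_M|\leq e^{c(n+\ell)d_M}|D_K|^{[M:K]}\prod_{\fp\nmid\ell}(N\fp)^{\rho_\fp}.
\]
\end{lemma}

\begin{proof}
Every ramification index $e$ of $M/K$ divides $u^4$, where $u:=\operatorname{lcm}(1,\dots,n+\ell)\leq4^{n+\ell}$. At a prime $\mathfrak P$ of index $e$, the exponent of the different is $0$ if $e=1$, and is always at most $e-1+\ord_{\mathfrak P}e$ \cite[Chapter III, Theorem 2.6]{Ne}. So the relative discriminant has order at most $\rho_\fp+[M:K]\ord_\fp u^4$ at $\fp$. Take norms, and use $\rho_\fp\leq[M:K]$ for $\fp\mid\ell$.
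\end{proof}

\begin{lemma}\label{Lunr}
Let $\fp\nmid\ell$. There is a set of at most $\nu_\fp$ zeros of $f$ in $\overline{K_\fp}$ with the following property. Let $\alpha,\alpha'$ be zeros outside this set, possibly equal, and let $a,a',a''$ be integers with $\ell\mid na+a'+a''$. Then $\alpha$, $\alpha'$ and all $\ell$-th roots of
\[
\gamma:=g(x)^a(x-\alpha)^{a'}(x-\alpha')^{a''}
\]
lie in the maximal unramified extension of $K_\fp$.
\end{lemma}

\begin{proof}
We may assume $\nu_\fp<n$, so that $\fp$ is not exceptional. Discard the zeros that reduce to multiple zeros of $\bar g:=g\bmod\fp$. Their number is at most $2\deg\gcd(\bar g,\bar g')\leq2\ord_\fp D(g)$. The other zeros are unramified by Hensel's lemma. It remains to show that $\ell\mid\ord_\fp\gamma$.

If $\ord_\fp x<0$, then $\ord_\fp\gamma=(na+a'+a'')\ord_\fp x$. If $\ord_\fp x\geq0$, then $\ord_\fp g(x)=m\ord_\fp y$, and each of $x-\alpha$, $x-\alpha'$ has order $0$ or $\ord_\fp g(x)$.
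\end{proof}

\subsection{Kummer curves}

Let $\Gamma$ be a subgroup of order $r\geq3$ of
\[
\{\be=(e_1,\dots,e_n)\in(\ell^{-1}\Z/\Z)^n:\ e_1+\dots+e_n=0\}.
\]
We take representatives $0\leq e_i<1$ and put $|\be|:=\sum e_i\in\Z$. Define the Laurent series
\[
Y_\be:=X^{|\be|}\prod_{i=1}^n(1-\alpha_i/X)^{e_i}=\sum_{i\geq0}\beta_{\be,i}X^{|\be|-i}.
\]
Then $Y_\be^\ell=\prod_i(X-\alpha_i)^{\ell e_i}$, and the $\beta_{\be,i}$ lie in the field generated by the coefficients of this polynomial.

The $Y_\be$ generate a Kummer extension of $\OQ(X)$ of degree $r$, which is the function field of a smooth projective curve $\cC$. It is unramified outside the $\alpha_i$, so the canonical bundle $\Omega$ has degree at most $r(n-2)$. The poles $\infty_\chi$ of $X$ are simple and are indexed by the characters $\chi$ of $\Gamma$; at $\infty_\chi$ the function $Y_\be$ has expansion $\chi(\be)\sum_i\beta_{\be,i}X^{|\be|-i}$. Decomposing into eigenspaces, we see that the functions with poles only at the $\infty_\chi$, of order at most $N$, have the basis
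\begin{equation}\label{basis}
X^aY_\be\qquad(\be\in\Gamma,\ a\geq0,\ a+|\be|\leq N).
\end{equation}

Fix $P\in\cC(\OQ)$ with $X(P)=x$. We work in a number field $F\supset K$ containing the $\alpha_i$, the $Y_\be(P)$ and the $\ell$-th roots of unity. Put
\[
A_v:=|\ell|_v^{-2(1-\delta_v)}\max(1,|\alpha_1|_v,\dots,|\alpha_n|_v),\qquad
\lambda_v:=\max\big(0,\log(|x|_v/A_v)\big),
\]
\[
B:=1+\int\log A_v,\qquad L:=\int\lambda_v .
\]
Both $A_v$ and $\lambda_v$ depend only on the place of $K$ below $v$, and $\lambda_v=0$ unless that place is in $S$. By \eqref{roots},
\begin{equation}\label{LB}
B\leq h(f)+2\log\ell+2,\qquad h(x)\leq L+B .
\end{equation}
For $e\in\ell^{-1}\Z\cap[0,1)$ we have $\sum_i|\binom ei|\leq2$ and $\ell^{2i}\binom ei\in\Z$. Hence
\begin{equation}\label{series}
\sum_i|\beta_{\be,i}|_vA_v^{-i}\leq2^n\quad(v\text{ infinite}),\qquad
|\beta_{\be,i}|_v\leq A_v^i\quad(v\text{ finite}).
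\end{equation}

Suppose $\lambda_v>0$. Then the series $Y_\be$ converge $v$-adically at $x$. Their sums are non-zero and satisfy the same multiplicative relations as the $Y_\be(P)$. So there is a unique character $\chi$ such that
\[
Y_\be(P)=\chi(\be)\sum_i\beta_{\be,i}x^{|\be|-i}\quad\text{in }F_v\qquad(\be\in\Gamma).
\]
We then say that $v$ has \emph{type} $\chi$. Places with $\lambda_v=0$ have no type. Let $L_\chi$ be the contribution to $L$ of the places of type $\chi$, so that $\sum_\chi L_\chi=L$.

\subsection{A vanishing lemma}

Fix a character $\chi_0$, an integer $k\geq1$ and a real number $\Theta>0$. A \emph{weight} is a rational vector $\theta=(\theta_\chi)_\chi$ with
\[
\theta_{\chi_0}=0,\qquad\sum_\chi\theta_\chi=0,\qquad|\theta_\chi|\leq\Theta .
\]
Let $\theta_1,\dots,\theta_k$ be weights and $\tau\in[0,\Theta]$ a rational number, such that
\begin{equation}\label{sep}
\sum_\chi|\theta_{i,\chi}-\theta_{i',\chi}|\geq2\tau\qquad(i\neq i').
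\end{equation}
To each $\chi$ we attach a basis $Z_\chi$ of linear forms in variables $W_1,\dots,W_k$, and a vector $\omega_\chi\in\Q^k$:
\begin{align*}
Z_\chi&:=(W_1,\dots,W_k),&\omega_\chi&:=(\theta_{1,\chi},\dots,\theta_{k,\chi})\qquad(\chi\neq\chi_0),\\
Z_{\chi_0}&:=(W_1,W_2-W_1,\dots,W_k-W_1),&\omega_{\chi_0}&:=(\tau/k-\tau,\tau/k,\dots,\tau/k).
\end{align*}
For $J\geq1$ let $\cF$ be the following vector bundle on $\cC$. Its sections are the forms $\Phi$ of degree $J$ in $W$, with coefficients regular away from the $\infty_\chi$, such that for all $\chi$ and all multi-indices $\bu$ of degree $J$ the coefficient of $Z_\chi^\bu$ in $\Phi$ has a pole of order at most $n+\omega_\chi\cdot\bu$ at $\infty_\chi$.

\begin{lemma}\label{Lvan}
If $rk\Theta\leq1$, then evaluation at $P$ maps $H^0(\cC,\cF)$ onto the space of all forms of degree $J$ in $\OQ[W]$.
\end{lemma}

\begin{proof}
Let $q$ be a common denominator of the $\omega_{\chi,i}$. Let $\pi:\cC'\to\cC$ be the cyclic cover obtained by adjoining $X^{1/q}$; it is totally ramified above each $\infty_\chi$. Let $\cE$ be the bundle of linear forms in $W$ on $\cC'$ with local basis $(X^{\omega_{\chi,i}}Z_{\chi,i})_i$ above $\infty_\chi$, and $(W_i)_i$ elsewhere. It has degree $q\sum_{\chi,i}\omega_{\chi,i}=0$.

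We show that $\cE$ is semistable. If not, its maximal destabilizing subbundle $\mathcal G$ is Galois invariant, so the generic fibre of $\mathcal G$ descends to a subspace $V$ over $\OQ(\cC)$, of dimension $\rho$ say. Let $p_I$ and $p_{\chi,I}$ be the Pl\"ucker coordinates of $V$ in the bases $W$ and $Z_\chi$, where $\#I=\rho$. With $\omega_\chi(I):=\sum_{i\in I}\omega_{\chi,i}$ we have
\[
\frac{\deg\mathcal G}q=\sum_{X(Q)\neq\infty}\min_I\ord_Qp_I+\sum_\chi\min_I\big(\ord_{\infty_\chi}p_{\chi,I}+\omega_\chi(I)\big).
\]
If $V$ is not defined over $\OQ$, then $\sum_{Q\in\cC}\min_I\ord_Qp_I\leq-1$, and the right-hand side is at most $-1+rk\Theta\leq0$. So let $V$ be defined over $\OQ$. Then the right-hand side equals
\[
\sum_\chi\min\{\omega_\chi(I):p_{\chi,I}\neq0\}.
\]

Suppose that $V$ is spanned by some of the $W_i$. Then the terms with $\chi\neq\chi_0$ add up to $0$. Each $W_i$ involves $Z_{\chi_0,1}$, so the term of $\chi_0$ is $\rho\tau/k-\tau\leq0$.

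Otherwise, a reduced echelon basis of $V$ gives sets $I,I'$ with $p_Ip_{I'}\neq0$ that differ by exchanging one index $i$ for an index $i'$. By \eqref{sep}, the terms with $\chi\neq\chi_0$ add up to at most
\[
\sum_{\chi\neq\chi_0}\min\big(\omega_\chi(I),\omega_\chi(I')\big)=-\tfrac12\sum_\chi|\theta_{i,\chi}-\theta_{i',\chi}|\leq-\tau ,
\]
while the term of $\chi_0$ is at most $\tau$. So $\deg\mathcal G\leq0$ in every case, which is a contradiction.

In characteristic $0$, symmetric powers of a semistable bundle on a curve are semistable \cite[Section 6.4]{La}. Hence
\[
\cF':=\Sym^J\cE\otimes\pi^*\mathcal O\Big((n-1)\sum_\chi\infty_\chi-P\Big)
\]
is semistable, of slope $q((n-1)r-1)>\deg\pi^*\Omega$. Since $\lfloor t\rfloor>t-1$, it is a subsheaf of full rank of $\pi^*(\cF(-P))$. A non-zero map $\cF(-P)\to\Omega$ would give a non-zero map $\cF'\to\pi^*\Omega$, which is impossible. By Serre duality $H^1(\cC,\cF(-P))=0$, and the lemma follows.
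\end{proof}

\subsection{A height inequality}

From now on $\Theta:=(LB)^{-1/2}$. For a non-zero $w\in F^k$ put $\cH(w):=\int\log\|w\|_v$, where
\[
\|w\|_v:=\begin{cases}
\max_i|w_i|_v&\text{if }\lambda_v=0,\\
\max_i|w_i|_ve^{\theta_{i,\chi}\lambda_v}&\text{if $v$ has type }\chi\neq\chi_0,\\
\max\big(|w_1|_ve^{-\tau\lambda_v},\ \max_i|w_i-w_1|_v\big)&\text{if $v$ has type }\chi_0 .
\end{cases}
\]

\begin{proposition}\label{Pmain}
There are constants $c_0,c_1,c_2\geq1$ such that the following holds if $L\geq(nrk)^{c_0}B$.

{\rm(i)} Every weight $\theta$ satisfies $|\sum_\chi\theta_\chi L_\chi|\leq c_1nr$. For every $\chi$ we have $|L_\chi-L/r|\leq c_1nr/\Theta\leq L/(2r)$.

{\rm(ii)} If \eqref{sep} holds, then every non-zero $w\in F^k$ satisfies
\[
\cH(w)\geq-c_2\Big(\frac{\tau L}{rk}+nrk^2\Big).
\]
\end{proposition}

Part (i) is a version of Weil's decomposition theorem; compare \cite{Bo1,Ha}.

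\begin{proof}
Put
\[
j:=\lceil L/(rk^2)\rceil,\quad J:=kj,\quad N:=n+\lfloor J\Theta\rfloor,\quad
E:=\binom{J+k-1}{k-1},\quad E':=\binom{J-j+k-1}{k-1}.
\]
Then $E\leq3E'$, because $E/E'\leq(1-1/k)^{1-k}$ for $k\geq2$. Let $\mathcal P$ be the space of forms of degree $J$ in $W$ with coefficients in the span of \eqref{basis}. We use the basis $X^aY_\be W^\bu$ of $\mathcal P$. The \emph{size} at $v$ of a linear form on $\mathcal P$ is its largest absolute value on this basis. We have $G:=\dim\mathcal P\leq r(N+1)(J+1)^{k-1}$. So, for $c_0$ large enough,
\begin{equation}\label{sizes}
rk\Theta\leq1,\qquad J\leq\frac{2L}{rk},\qquad n\leq J\Theta,\qquad n+\log G\leq J\Theta B\leq J .
\end{equation}

\emph{The conditions at infinity.} Let $U_{\chi,\bu,a}(\Phi)$ be the coefficient of $X^aZ_\chi^\bu$ in the expansion of $\Phi$ at $\infty_\chi$. The subspace $H^0(\cC,\cF)$ of $\mathcal P$ is defined by the vanishing of the forms
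\[
U_{\chi,\bu,a}\qquad(n+\omega_\chi\cdot\bu<a\leq N).
\]
There are at most $3rJ\Theta E$ of them, and $N-a\leq2J\Theta$ for each.

We have $\omega_{\chi_0}\cdot\bu=\tau(j-u_1)$. So for $\chi=\chi_0$ and $a>n+\tau j$ all $\bu$ occur. For these $a$ we replace the forms by the coefficients of $X^aW^\bu$, which does not change their span. The number of forms at $\chi_0$ that are not replaced is at most $\sum_\bu(\tau u_1+1)=(\tau j+1)E$. Call these forms \emph{special}.

The coefficients of a monomial $W^\bu$ in the basis $Z_{\chi_0}$ are non-negative integers with sum at most $2^J$. By \eqref{series}, each of our forms has size at most
\begin{equation}\label{Usize}
2^{n\delta_v}A_v^{2J\Theta},\qquad\text{multiplied by $2^{J\delta_v}$ if it is special.}
\end{equation}
From these forms choose a basis $\mathcal U$ of their span.

\emph{The conditions at $P$.} Let $\partial:=\sum_iw_i\,\partial/\partial W_i$. For a multi-index $\bt$ of degree $J-j$, let $V_\bt(\Phi)$ be the coefficient of $W^\bt$ in $\partial^j\Phi(P,W)/j!$. As $w\neq0$, the operator $\partial^j$ maps the forms of degree $J$ onto those of degree $J-j$. By Lemma \ref{Lvan}, the $E'$ forms $V_\bt$ are linearly independent on $H^0(\cC,\cF)$. Hence the matrix whose rows are the elements of $\mathcal U$ and the $V_\bt$ has a non-zero minor $\mathcal D\in F$ that uses all rows. We estimate $|\mathcal D|_v$.

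Put $\|w\|_v^*:=e^{\tau\lambda_v/k}\|w\|_v$ if $v$ has type $\chi_0$, and $\|w\|_v^*:=\|w\|_v$ otherwise. At a place of type $\chi$ we then have $\|w\|^*_v=\max_i|Z_{\chi,i}(w)|_ve^{\omega_{\chi,i}\lambda_v}$.

If $\lambda_v=0$, then $|x|_v\leq A_v$, and $V_\bt$ has size at most
\begin{equation}\label{V0}
2^{(n+J)\delta_v}A_v^N(\|w\|_v^*)^j .
\end{equation}

Now let $v$ have type $\chi$. Replace the $V_\bt$ by the coefficients of $Z_\chi^\bt$ in $\partial^j\Phi(P,W)/j!$. This is a unimodular row operation, and over $F_v$ the new rows are
\[
\sum_{\bu\geq\bt}\binom\bu\bt Z_\chi(w)^{\bu-\bt}\sum_{a\leq N}x^a\,U_{\chi,\bu,a}.
\]
The terms with $a>n+\omega_\chi\cdot\bu$ lie in the span of $\mathcal U$. So we may omit them without changing $|\mathcal D|_v$. In the other terms
\[
|x^a|_v\leq A_v^ae^{(n+\omega_\chi\cdot\bu)\lambda_v},\qquad
|Z_\chi(w)^{\bu-\bt}|_v\leq(\|w\|_v^*)^je^{-\omega_\chi\cdot(\bu-\bt)\lambda_v}.
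\]
Using \eqref{series} and $\binom\bu\bt\leq2^J$, we find that the resulting row has size at most
\begin{equation}\label{V1}
2^{(n+2J)\delta_v}A_v^N(\|w\|_v^*)^je^{(n+\omega_\chi\cdot\bt)\lambda_v}.
\end{equation}

\emph{The product formula.} The average of the multi-indices $\bt$ is $\frac{J-j}k(1,\dots,1)$, and the entries of $\omega_{\chi_0}$ add up to $0$. Put
\[
\mu:=\frac1k\sum_{i,\chi}\theta_{i,\chi}L_\chi,\qquad
\cH^*:=\int\log\|w\|_v^*=\cH(w)+\frac{\tau L_{\chi_0}}k .
\]
We bound $|\mathcal D|_v$ by the product of the sizes of the rows, with a factor $G^{\delta_v}$ for each row. Then $\int\log|\mathcal D|_v=0$ and \eqref{Usize}--\eqref{V1} give
\begin{align*}
0\leq{}&3rJ\Theta E\,(n+2J\Theta B+\log G)+(\tau j+1)EJ\\
&+E'\big(j\cH^*+(J-j)\mu+nL+NB+n+2J+\log G\big).
\end{align*}
By \eqref{sizes}, the first term is at most $9rEJ^2/L\leq18Ej$. Also $NB\leq2J$ and $nL\leq nrk^2j$. Dividing by $E'j$, we obtain
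\begin{equation}\label{key}
\cH^*+(k-1)\mu\geq-c\Big(\frac{\tau L}{rk}+nrk^2\Big).
\end{equation}

Take first $k=1$, $\tau=0$, $w=1$ and $\theta_1=\pm\theta$. Then $\cH^*=\pm\sum_\chi\theta_\chi L_\chi$, and \eqref{key} gives the first assertion of (i). Given distinct characters $\chi,\chi'$, choose $\chi_0$ different from both, which is possible as $r\geq3$. Take $\theta_\chi=-\theta_{\chi'}\in[\Theta/2,\Theta]$ and all other entries $0$. We get $|L_\chi-L_{\chi'}|\leq cnr/\Theta$. This gives the rest of (i), after enlarging $c_0$.

For general $k$, part (i) shows that $|\mu|\leq c_1nr$ and $L_{\chi_0}\leq2L/r$. So (ii) follows from \eqref{key}.
\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}(i)}\label{S4}

Let $M\supset K$ be a number field of degree $d_M$ containing the $\ell$-th roots of unity, all $\beta_{\be,i}$ and all $Y_\be(P)$. It need not contain the $\alpha_i$. The type of a place depends only on its restriction to $M$. Let $T$ be the set of places of $M$ above $S$, and $Q_T$ the product of the norms of the finite ones. Then
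\[
d_M\leq2\#T,\qquad\#T\leq[M:K]s,\qquad Q_T\leq Q_S^{[M:K]}.
\]

\begin{proposition}\label{Pbox}
Assume that $\ell\leq r\leq4d_M$. Then
\[
h(x)\leq e^{cn\#T/\ve^2}\big(|D_M|^{1+\ve}Q_T^\ve\big)^{1/(r-2)}(1+h(f)).
\]
\end{proposition}

\begin{proof}
Let $k:=\lceil100c_2/\ve\rceil$. By \eqref{LB} we may assume that $L\geq(nrk)^{c_0}B$, and it suffices to bound $L/B$. All places below are places of $M$. Fix $\chi_0$ and put
\[
\kappa:=\frac{\log|D_M|}{d_M},\qquad\kappa':=\frac{\log Q_T}{d_M},\qquad
\iota:=\frac\ve4(\kappa+\kappa')+4(c_1+c_2+1)nrk^2 .
\]
Choose a rational $\tau$ such that $\sigma:=\tau L_{\chi_0}$ satisfies
\[
0\leq\sigma-(\iota+c_1nr+\kappa+3\kappa')\leq1 .
\]
Then $2c_2\sigma/k<\iota/2$, and $\tau L/r\leq2\sigma$ by Proposition \ref{Pmain}(i). Hence
\begin{equation}\label{iota}
c_2\Big(\frac{\tau L}{rk}+nrk^2\Big)<\iota .
\end{equation}

For infinite $v$ of type $\chi_0$, put $q_v:=\tau\lambda_v$. For finite $v$ of type $\chi_0$, let $q_v$ be the largest number $\leq\tau\lambda_v$ with $d_vq_v\in\Z\log Nv$. Put $q_v:=0$ at all other places. Then $q:=\int q_v\geq\sigma-\kappa'$.

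Let $\mathcal N$ be the number of weights with entries in $\tau\Z$. Any two distinct ones satisfy \eqref{sep}. Choosing $r-2$ entries freely in $[0,\Theta/r]$, we see that
\begin{equation}\label{Nlow}
\mathcal N\geq\Big(\frac\Theta{r\tau}\Big)^{r-2}\geq\Big(\frac{\sqrt{L/B}}{2r^2\sigma}\Big)^{r-2}.
\end{equation}
We now bound $\mathcal N$ from above.

\emph{Boxes.} Write $\theta(v):=\theta_\chi\lambda_v$ if $v$ has type $\chi$, and $\theta(v):=0$ if $\lambda_v=0$. For each finite $v$ of type different from $\chi_0$, divide $\mathbb R/\Z\log Nv$ into $\lceil\log Nv\rceil$ intervals of length at most $1$. The box principle gives a set $\mathcal W$ of our weights, with
\[
\#\mathcal W\geq\mathcal N\prod_{v\in T,\ v\nmid\infty}\lceil\log Nv\rceil^{-1},
\]
and real numbers $\gamma_v$, such that $d_v(\gamma_v-\theta(v))\in[0,1]+\Z\log Nv$ for all these $v$ and all $\theta\in\mathcal W$. Put $\gamma_v:=0$ at the other finite places. Choose $\gamma_v$ at the infinite places so that $\int\gamma_v=q-\iota$. For $\theta\in\mathcal W$ let
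\[
\mathcal B_\theta:=\{z\in M^*:\ |z|_v\leq e^{\gamma_v-\theta(v)}\text{ for all }v\}.
\]
By Proposition \ref{Pmain}(i), we have $|\int\theta(v)|\leq c_1nr$.

The conditions at the finite places define a fractional ideal. If $t_M$ is the number of finite places in $T$, its inverse has norm at least $e^{-t_M}\prod_{v\nmid\infty}e^{d_v(\gamma_v-\theta(v))}$. We apply van der Corput's theorem \cite[Chapter III]{Ca}: a compact symmetric convex body in $\mathbb R^{d_M}$, of volume at least $2^{d_M}a$ times the covolume of a lattice, contains at least $2\lfloor a\rfloor$ non-zero lattice points. Here we may take
\[
a:=|D_M|^{-1/2}\exp\big(d_M(q-\iota-c_1nr)-t_M\big).
\]
Since $t_M\leq2d_M\kappa'$, the choice of $\sigma$ gives $a\geq1$. Thus $\#\mathcal B_\theta\geq a$.

\emph{Cells.} At a place $v$ of type $\chi_0$, all the $\mathcal B_\theta$ lie in the same disc $|z|_v\leq e^{\gamma_v}$ of $M_v$. Divide this disc into at most $(4^{\delta_v}e^{q_v})^{d_v}$ parts of diameter at most $e^{\gamma_v-q_v}$. Doing so at all places of type $\chi_0$, we divide $\bigcup\mathcal B_\theta$ into at most $(4e^q)^{d_M}$ cells.

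Two distinct elements $z,z'$ of the same $\mathcal B_\theta$ lie in different cells, since otherwise
\[
0=\int\log|z-z'|_v\leq\log2+c_1nr-\iota<0 .
\]
Suppose that one cell contains elements $w_i\in\mathcal B_{\theta_i}$ for $k$ distinct $\theta_1,\dots,\theta_k\in\mathcal W$. Then $\tau\leq\Theta$, since some $\theta_i$ is non-zero. The vector $w=(w_1,\dots,w_k)$ satisfies $\|w\|_v\leq e^{\gamma_v-q_v}$ for every $v$. So $\cH(w)\leq-\iota$, which contradicts Proposition \ref{Pmain}(ii) and \eqref{iota}.

Each cell therefore contains fewer than $k$ of the pairs $(\theta,z)$ with $z\in\mathcal B_\theta$. Hence $a\,\#\mathcal W\leq k(4e^q)^{d_M}$. The number $q$ cancels, and we get
\[
\mathcal N\leq k\,4^{d_M}|D_M|^{1/2}e^{d_M(\iota+c_1nr)+t_M}\prod_{v\in T,\ v\nmid\infty}\lceil\log Nv\rceil .
\]
As $\lceil\log Nv\rceil^2\leq c\ve^{-2}(Nv)^{\ve/4}$, it follows that
\[
\mathcal N^2\leq e^{cnr\#T/\ve^2}|D_M|^{1+3\ve/4}Q_T^{3\ve/4}.
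\]
Further, $\sigma\leq cnrk^2(1+\kappa+\kappa')$ and $r\leq4d_M$ give
\[
r^4\sigma^2\leq e^{cn\#T/\ve^2}(|D_M|Q_T)^{\ve/(4r)} .
\]
By \eqref{Nlow}, we have $L/B\leq4r^4\sigma^2\mathcal N^{2/(r-2)}$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Gamma$ be generated by $\be:=\ell^{-1}(1-n,1,\dots,1)$, so that $r=\ell$. Then $Y_\be^\ell=g(X)(X-\alpha_1)^{a'}$ with $\ell\mid n+a'$. Let $\zeta$ be a primitive $\ell$-th root of unity. We may take
\[
M:=K(\alpha_1,\zeta,Y_\be(P)).
\]
We have $[M:K(\alpha_1)]\leq\ell\varphi(\ell)$ and $d_M\geq\varphi(\ell)\geq\ell/2$. Lemma \ref{Lunr} gives $\rho_\fp\leq\ell\varphi(\ell)\nu_\fp$ for $\fp\nmid\ell$. By Lemma \ref{Ldisc},
\[
|D_M|\leq e^{c(n+\ell)d_M}\Delta^{\ell\varphi(\ell)} .
\]
Now apply Proposition \ref{Pbox}, using $[M:K]\leq n\ell\varphi(\ell)$ and $\ell\varphi(\ell)/(\ell-2)\leq\ell+3$.
\end{proof}

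\begin{proof}[Proof of Theorem \ref{T2}]
We use the same group $\Gamma$. As $\ell\mid n$, we now have $\be=\ell^{-1}(1,\dots,1)$ and $Y_\be^\ell=g$. So we may take $M:=K(\zeta,Y_\be(P))$, of degree at most $\ell\varphi(\ell)$ over $K$. Since $Y_\be(P)^\ell=(b/a_0)y^m$, this field is unramified at every $\fp\nmid\ell$ with $\ord_\fp(b/a_0)=0$. Hence
\[
|D_M|\leq e^{c(n+\ell)d_M}(|D_K|R)^{\ell\varphi(\ell)},
\]
and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}{\rm(i)}]
Let $\ell=2$, and let $\Gamma$ be generated by
\begin{align*}
\be_1&:=\tfrac12(1,1,1,\dots,1),&\be_2&:=\tfrac12(1,1,0,\dots,0)&&\text{if $n$ is even,}\\
\be_1&:=\tfrac12(0,1,1,\dots,1),&\be_2&:=\tfrac12(1,0,1,\dots,1)&&\text{if $n$ is odd.}
\end{align*}
Then $r=4$, and we may take $M:=K(\alpha_1,\alpha_2,Y_{\be_1}(P),Y_{\be_2}(P))$. We have $[M:K]\leq4n^2$. At most $2n\nu_\fp$ ordered pairs of zeros meet the set in Lemma \ref{Lunr}, so $\rho_\fp\leq8n\nu_\fp$ for $\fp\nmid2$. Thus $|D_M|\leq e^{cnd_M}\Delta^{8n}$, and Proposition \ref{Pbox} gives the result.
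\end{proof}

\section{Proof of Theorem \ref{T3}(ii)}

Let $n$ be odd, and keep $\Gamma$, $\be_1$, $\be_2$ from the last proof. Then $Y_{\be_i}^2=g(X)/(X-\alpha_i)$.

Suppose first that $f$ splits over $K$. Then the field $M$ of that proof has degree at most $4$ over $K$, and it is unramified at each $\fp\nmid2$ with $\nu_\fp=0$. Non-zero values of $\nu_\fp$ are at least $2$, so $|D_M|\leq e^{cnd}\Delta^2$. Proposition \ref{Pbox} with $\ve=1$ then suffices.

We may therefore assume that $\alpha_1$ and $\alpha_2$ are conjugate over $K$. We apply the box principle in the smaller field
\[
M_1:=K(\alpha_1,y_1),\qquad y_1^2=g(x)/(x-\alpha_1).
\]
Its degree is $d_1\leq2nd$. By Lemmas \ref{Ldisc} and \ref{Lunr},
\begin{equation}\label{DM1}
|D_{M_1}|\leq e^{cn^2d}\Delta^2 .
\end{equation}
Let $z\mapsto z'$ be a $K$-embedding of $M_1$ with $\alpha_1'=\alpha_2$. Choose $P$ with $Y_{\be_1}(P)=y_1$ and $Y_{\be_2}(P)=y_1'$. Let $\chi_0$ be the trivial character, and put $k:=\lceil4c_2\rceil$ and $\kappa':=d^{-1}\log Q_S$. As before we may assume $L\geq(4nk)^{c_0}B$.

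For a place $v$ of $M_1$ with $\lambda_v>0$, let $\eta_v=\pm1$ be the value at $\be_1$ of the type of any place of $F$ above $v$. This depends only on $v$. A place $u$ of $F$ induces two places $v_1,v_2$ of $M_1$, through $z\mapsto z$ and $z\mapsto z'$. If $u$ has type $\chi$, then $\chi(\be_i)=\eta_{v_i}$.

Let $\tau>0$ be a rational number, to be fixed below. Consider the numbers $\vartheta\in\tau\Z\cap[0,\Theta/2]$. For each of them, and each place $p$ of $K$ with $\lambda_p>0$, choose $\pi_p(\vartheta)\in K_p^*$ such that
\[
\big|\log|\pi_p(\vartheta)|_p+\vartheta\lambda_p\big|\leq\begin{cases}0&\text{if $p$ is infinite,}\\ d_p^{-1}\log Np&\text{if $p$ is finite.}\end{cases}
\]
For $v$ above such a $p$ put $\xi_v:=\pi_p(\vartheta)^{\eta_v}$, and put $\xi_v:=1$ at all other places of $M_1$. By Proposition \ref{Pmain}(i),
\[
\Big|\int\log|\xi_v|_v\Big|\leq\kappa'+\vartheta\Big|\sum_\chi\chi(\be_1)L_\chi\Big|\leq\kappa'':=\kappa'+8c_1n .
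\]
Put $\Lambda:=|D_{M_1}|^{1/(2d_1)}e^{\kappa''}$ and $\Xi:=|D_{M_1}|^{1/2}e^{2d_1\kappa''}$. Minkowski's theorem gives $z(\vartheta)\in M_1^*$ such that the numbers $\zeta_v(\vartheta):=z(\vartheta)/\xi_v$ satisfy $|\zeta_v(\vartheta)|_v\leq\Lambda^{\delta_v}$ for all $v$. Let $\mathfrak b$ be the integral ideal with $\ord_v\mathfrak b=\ord_v\zeta_v(\vartheta)$. By the product formula,
\[
\log N\mathfrak b+\sum_{v\mid\infty}d_v\log\big(\Lambda/|\zeta_v(\vartheta)|_v\big)\leq\log\Xi ,
\]
and all terms on the left are non-negative.

We classify the $\vartheta$ by $\mathfrak b$ and by the integer parts of the terms of this sum. The number of possible $\mathfrak b$ is at most
\[
\Xi^{1+\ve}\sum_{\mathfrak a}(N\mathfrak a)^{-1-\ve}\leq\Xi^{1+\ve}(2/\ve)^{d_1}.
\]
The number of possible vectors of integer parts is at most $\Xi^\ve(1-e^{-\ve})^{-d_1}\leq\Xi^\ve(2/\ve)^{d_1}$. For $\vartheta,\tilde\vartheta$ in the same class, the quotient $\varrho_v:=\zeta_v(\vartheta)/\zeta_v(\tilde\vartheta)$ satisfies
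\begin{equation}\label{rho1}
\big|\log|\varrho_v|_v\big|\leq\delta_v\qquad\text{for all }v.
\end{equation}
We subdivide the classes so that, in addition,
\begin{equation}\label{rho2}
|\varrho_v-1|_v\leq e^{-\tau\lambda_v}\qquad\text{whenever }\lambda_v>0 .
\end{equation}
This requires at most $(ce^{\tau\lambda_v})^{d_v}$ parts for an infinite $v$, and at most $Nv\cdot e^{d_v\tau\lambda_v}$ for a finite one. The total number of classes is thus at most
\[
\mathcal M:=\Xi^{1+2\ve}(2/\ve)^{2d_1}e^{d_1(c+\kappa'+\tau L)} .
\]

Suppose that one class contains $k$ distinct numbers $\vartheta_1,\dots,\vartheta_k$. Put
\[
z_i:=\frac{z(\vartheta_i)}{z(\vartheta_1)},\qquad w_i:=\frac{z_i}{z_i'},\qquad
\theta_{i,\chi}:=(\vartheta_i-\vartheta_1)\big(\chi(\be_1)-\chi(\be_2)\big).
\]
Then $\tau\leq\Theta$, and the $\theta_i$ are weights satisfying \eqref{sep}. Write $\varrho_{i,v}:=\zeta_v(\vartheta_i)/\zeta_v(\vartheta_1)$. If $u$ is a place of $F$ of type $\chi$ above $p$, then in $F_u$ we have
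\[
w_i=\frac{\varrho_{i,v_1}}{\varrho_{i,v_2}}\Big(\frac{\pi_p(\vartheta_i)}{\pi_p(\vartheta_1)}\Big)^{\chi(\be_1)-\chi(\be_2)} .
\]
If $\lambda_u=0$, the same formula holds without the last factor. For $\chi=\chi_0$ that factor is $1$, so \eqref{rho1} and \eqref{rho2} give $|w_i-1|_u\leq c^{\delta_u}e^{-\tau\lambda_u}$. At the other places we use \eqref{rho1} and the choice of $\pi_p$. Since $w_1=1$ and $L_{\chi_0}\geq L/8$, we obtain
\[
\cH(w)\leq c+4\kappa'-\tau L/8 .
\]
On the other hand, Proposition \ref{Pmain}(ii) and the choice of $k$ give $\cH(w)\geq-\tau L/16-cn$. Hence $\tau L\leq64\kappa'+c_3n$, where $c_3$ does not depend on $\tau$.

Now fix $\tau$ with $0<\tau L-(64\kappa'+c_3n)\leq1$. Then every class has fewer than $k$ elements, so $\Theta/(2\tau)\leq k\mathcal M$. It follows that
\[
L/B\leq(2k\tau L\,\mathcal M)^2\leq e^{cn^2d/\ve}Q_S^{cn}|D_{M_1}|^{1+2\ve}.
\]
We replace $\ve$ by $\ve/4$, and use \eqref{DM1}, \eqref{LB} and $d\leq2s$. This proves Theorem \ref{T3}(ii). \qed

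\end{document}
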